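# Locally conformally Kähler classes on Kato manifolds, and bi-Hermitian Kato surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a numerical criterion for a twisted cohomology class on a Kato manifold of any dimension to contain a locally conformally Kähler (lcK) form. Every class that contains a taming locally conformally symplectic form satisfies the criterion. As a consequence we compute the Lee classes of all Kato surfaces, answering questions of Brunella and of Apostolov–Dloussky. We also prove the Apostolov–Bailey–Dloussky conjecture and determine which intermediate Kato surfaces are bi-Hermitian.

## 1. Introduction

Let $B\subset\mathbb C^n$, $n\ge2$, be the unit ball. Let $\pi:\widehat B\to B$ be a nontrivial proper modification over $0$, with $\widehat B$ smooth, and put $E=\pi^{-1}(0)$. Let $\sigma$ be a holomorphic embedding of a neighbourhood of $\overline B$ into $\widehat B$ with $\sigma(0)\in E$. Removing $\sigma(B)$ and gluing the two boundary spheres by $\sigma\pi$ gives a *Kato manifold* $X$, with *germ* $\gamma=\pi\sigma$. Every minimal surface with $b_2>0$ and a global spherical shell arises this way [Ka, Dl1].

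Let $\widetilde X$ be the infinite cyclic cover of $X$, and let $g$ be the deck generator that moves points inwards. A form $\Omega$ on $\widetilde X$ has *multiplier* $c>0$ if $g^*\Omega=c\,\Omega$. We write $H^*(X;c)$ for the cohomology of the complex of real forms with multiplier $c$.

A closed real 2-form with a multiplier is *taming* if its $(1,1)$-part is positive definite. It is *lcK* if it is moreover of type $(1,1)$. These forms correspond to conformal classes of taming locally conformally symplectic forms and of lcK metrics on $X$. The Lee class is $\log c\in\mathbb R\cong H^1(X,\mathbb R)$. Let $\mathcal C(X)\subset\mathcal T(X)$ be the sets of multipliers of lcK forms and of taming forms.

For a Kato surface $S$, put
$$k(S)=\lim_{m\to\infty}(\operatorname{ord}_0\gamma^m)^{1/m},$$
where $\operatorname{ord}_0$ is the least vanishing order of a component. The normal forms of [Dl1, Fa] give the following values for minimal surfaces.

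| Type | Germ | $k(S)$ |
|---|---|---|
| Enoki | $d\gamma_0$ has a nonzero eigenvalue | $1$ |
| Inoue–Hirzebruch | monomial | spectral radius of the exponent matrix |
| intermediate | $(\lambda y^sx+Q(y),\,y^k)$ | $k$ |

In the last row $k\ge2$, $s\ge1$, $\lambda\in\mathbb C^*$, and $Q$ is a polynomial with $Q(0)=0$.

### Previous results

* Brunella [Br] proved that $\mathcal C(S)$ is an open subset of $(0,1)$ containing some interval $(0,\varepsilon)$. He left open whether it is an interval. Further values on parabolic and hyperbolic Inoue surfaces come from anti-self-dual metrics [FP].
* In higher dimension, $X$ is lcK if and only if $\widehat B$ is Kähler [IOPR, Theorem 10.3]. This does not determine which classes occur.
* Apostolov and Dloussky [AD2] proved that $\mathcal T(S)=(0,1)$ for Enoki surfaces. For the other types they proved that $\mathcal T(S)=(0,b)$ with $b\le1/k(S)$. They asked whether this bound is sharp, and whether $\mathcal C(S)=\mathcal T(S)$.
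* Apostolov, Bailey and Dloussky [ABD, §4] asked whether the class of a taming form on a Kato surface always contains an lcK form. They also conjectured a correspondence between lcK and bi-Hermitian structures, and proved one direction of it.
* Fujiki and Pontecorvo [FP] identified intermediate Kato surfaces as the remaining open case of the existence problem for bi-Hermitian structures. Obstructions were found in [AD2]; see also the survey [Po].

### New results

Classes in $H^2(X;c)$ correspond to real divisors $Z$ supported on $E$ (Lemma 1). Such a divisor has a total transform $Z_m$ in $\widetilde X$, starting in the $m$-th fundamental domain. An irreducible compact curve $C\subset\widehat B$ has a compact strict transform $\widetilde C\subset\widetilde X$ (Lemma 2).

**Theorem A.** *Let $X$ be a Kato manifold of dimension $n\ge2$ and let $c>0$. For the class in $H^2(X;c)$ corresponding to $Z$, the following are equivalent.*

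1. *It contains an lcK form.*
2. *It contains a taming form.*
3. *We have $c<1$, the divisor $-Z$ is $\pi$-ample, and*
$$R(c,Z):=\sup_{C}\ \frac{\sum_{m\ge1}c^m\,Z_m\cdot\widetilde C}{-Z\cdot C}<1 .$$

*In particular $\mathcal C(X)=\mathcal T(X)$. This set is a nonempty interval $(0,c_X)$ if $\pi$ is projective, and is empty otherwise.*

**Theorem B.** *Let $S$ be a Kato surface, and let $S'$ be obtained from $S$ by finitely many (possibly zero) point blow-ups. Then*
$$\mathcal C(S')=\mathcal T(S')=\bigl(0,\,1/k(S)\bigr).$$
*For $c$ in this interval, a class in $H^2(S;c)$ contains an lcK form if and only if it is positive on every compact curve of $\widetilde S$.*

A *bi-Hermitian structure* on a surface $(S,J_+)$ consists of a Hermitian metric and a second orthogonal complex structure $J_-\not\equiv\pm J_+$ with the same orientation. It determines a flat line bundle $L$ with positive real holonomy (see §7).

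**Theorem C.**

1. *Let $S$ be any class VII surface and $L$ a flat line bundle with positive real holonomy. Then $S$ has a bi-Hermitian structure with bundle $L$ and with $J_+\ne J_-$ everywhere if and only if $H^0(S,K_S^{-1}\otimes L)\neq0$ and $S$ has an $L^*$-valued lcK form.*
2. *The intermediate Kato surface with germ $(\lambda y^sx+Q(y),y^k)$ is bi-Hermitian if and only if*
$$(k-1)\mid s\qquad\text{and}\qquad \lambda\in(0,k^{-2})\subset\mathbb R .$$

The "only if" part of (1) is the missing direction of the conjecture in [ABD].

A proof of the global spherical shell conjecture has been announced in [OA]. Granting it, Theorem B and the known results on Hopf and Inoue–Bombieri surfaces determine the Lee classes of all class VII surfaces. None of our theorems depends on [OA].

### Method

We follow the strategy of Perri [Pe], who computed the Dolbeault cohomology of Kato manifolds. He cuts along the shell, reduces to $\widehat B$ by Mayer–Vietoris, and solves the remaining gluing equation by a geometric series in the contraction.

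We apply this strategy to positivity. Mayer–Vietoris reduces a twisted class to a divisor on $\widehat B$, and a geometric series gives a singular potential for the class. Condition (3) lets us truncate the series while keeping positivity, and the contraction controls the tail. We then glue by a regularized maximum, as Brunella does. Taking the maximum over all deck translates at once avoids any loss in the multiplier.

We normalize $dd^c=\frac i\pi\partial\bar\partial$. The letter $K$ denotes positive constants.

## 2. The cover, its cohomology and its curves

Extend $\pi$ by the identity outside $B$, and let $W$ be the compact closure of $\widehat B\setminus\sigma(\overline B)$. Then $\widetilde X$ is a chain of copies $W_m$ of $W$, $m\in\mathbb Z$, with $gW_m=W_{m+1}$. Let $U_m$ be the interior of $\bigcup_{j\ge m}W_j$.

Define a holomorphic map $p_m:U_m\to\widehat B$ by $p_m=(\sigma\pi)^{j-m}$ on $W_j$, and put $z_m=\pi p_m$. These maps extend across $\partial U_m$, and $z_{m+1}\circ g=z_m$. By the Schwarz lemma there is $\kappa<1$ such that
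$$z_m=\gamma\circ z_{m+1},\qquad |z_m|\le\kappa|z_{m+1}|\qquad\text{on }U_{m+1}.\tag{1}$$

Let $B_N$ be obtained from $U_0$ by replacing $U_N$ with a ball attached by $\sigma$, and let $o_N$ be the centre of this last ball. Thus $B_0=B$ and $B_1=\widehat B$. The map $B_{N+1}\to B_N$ is the modification $\pi$ at $o_N$, and between the last balls it equals $\gamma$.

Let $q_N:U_0\to B_N$ be $z_N$ on $U_N$ and the identity elsewhere. Then
$$q_N:\ U_0\setminus z_N^{-1}(0)\longrightarrow B_N\setminus\{o_N\}\quad\text{is biholomorphic.}\tag{2}$$
Indeed, by (1), $q_N$ agrees with $B_M\to B_N$ over the complement of the closed ball of radius $\kappa^{M-N}$ about $o_N$, for every $M>N$.

Let $E_i$ be the irreducible components of the divisor $E$.

**Lemma 1.** *Restriction to $W_0$ gives an isomorphism $H^2(X;c)\cong H^2(\widehat B,\mathbb R)=\bigoplus_i\mathbb R[E_i]$.*

*Proof.* Cover $X$ by the interior of $W$ and a shell around the gluing sphere. Their intersection consists of two shells. Shells have $H^1=H^2=0$, so Mayer–Vietoris gives $H^2(X;c)\cong H^2(W)$. In the same way $H^2(\widehat B)\cong H^2(W)$. Finally $\widehat B\setminus E$ is homotopy equivalent to $S^{2n-1}$, so
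$$H^2(\widehat B)\cong H^2(\widehat B,\widehat B\setminus E)\cong H_{2n-2}(E).\qquad\square$$

The class *corresponding to* $Z=\sum\zeta_iE_i$ is the one that restricts to $-[Z]$. We now construct a representative.

By a partition of unity, choose a function $G$ on $\widehat B\setminus E$ that is locally $\sum\zeta_i\log|f_i|$ plus a smooth function, where $f_i$ is a local equation of $E_i$. We arrange that $G=0$ near $\partial\widehat B$. Since divisors on a ball are principal, we also arrange that the smooth term vanishes near $\sigma(\overline B)$. Then $\alpha=dd^cG-[Z]$ is a smooth closed $(1,1)$-form supported in the interior of $W$.

Put $G_m=G\circ p_m$, $\alpha_m=p_m^*\alpha$ and $Z_m=p_m^*Z$, all extended by zero outside $U_m$. Then $\alpha_m$ is supported in $W_m$, the divisor $Z_m$ is supported in $z_m^{-1}(0)$, and
$$dd^cG_m=\alpha_m+[Z_m].\tag{3}$$
For $0\le m<N$ these objects are pulled back from $B_N$, where we use the same names. The class corresponding to $Z$ is represented by the locally finite sum
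$$\theta=\sum_{m\in\mathbb Z}c^m\alpha_m .$$

**Lemma 2.** *Let $C\subset\widehat B$ be an irreducible compact curve. For large $N$, its strict transform in $B_N$ misses $o_N$.*

*Proof.* Let $\nu_N$ be the lift to $B_N$ of the normalization of $C$. The finite sets $\nu_N^{-1}(o_N)$ decrease with $N$. Suppose that a point lies in all of them, and let $t$ be a local parameter there. We obtain nonconstant germs $f_N:(\mathbb C,0)\to(B,0)$ with $f_N=\gamma\circ f_{N+1}$. Since $C\subset E$, we also have $\gamma\circ f_1=0$.

Fix $r$, and let $A=\gamma^*$ act on the finite-dimensional space $V=\mathfrak m_0/\mathfrak m_0^r$. For large $j$ we have $V=\ker A^j\oplus\operatorname{im}A^j$. The map $f_1^*:V\to\mathbb C\{t\}/(t^r)$ kills the first summand because $f_1^*=f_{j+1}^*A^j$. It kills the second because $f_1^*A=0$. Hence $f_1\equiv0 \pmod{t^r}$ for all $r$, a contradiction. $\square$

By (2), this strict transform lifts to a compact curve $\widetilde C\subset U_0$. For $m\ge1$ it is not contained in $z_m^{-1}(0)$, so $Z_m\cdot\widetilde C\ge0$ whenever $Z\ge0$. By (3),
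$$\int_{\widetilde C}\theta=-Z\cdot C-\sum_{m\ge1}c^m\,Z_m\cdot\widetilde C,\tag{4}$$
and the sum is finite.

### Ampleness

On a smooth modification of $B$ over $0$, call an exceptional real divisor *ample* if it is a positive combination of relatively ample integral exceptional divisors. Call it *nef* if it is nonnegative on all compact curves. Relative ampleness of a line bundle can be tested on the fibre over $0$ [Na, §1]. We use the following standard facts.

* **(a)** The sum of an ample and a nef divisor is ample.
* **(b)** If $-Z$ is ample on $\widehat B$, then $-\sum_{m=0}^{N-1}t_mZ_m$ is ample on $B_N$ for $t_0\gg\dots\gg t_{N-1}>0$.
* **(c)** If $-D$ is ample, then the real line bundle $\mathcal O(-D)$ has a metric of positive curvature, smooth up to the boundary. Moreover all coefficients of $D$ are positive, by the negativity lemma.

Fix a Hermitian form $h$ on $\widehat B$, smooth up to the boundary.

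**Lemma 3.** *Suppose that $-Z\cdot C\ge\delta\int_Ch$ for some $\delta>0$ and all compact curves $C\subset\widehat B$. Then $-Z$ is ample.*

*Proof.* Since $|E_i\cdot C|\le K\int_Ch$, the hypothesis is open in $Z$. By convexity and scaling we may assume that $Z$ is integral. Lelong's inequality gives $\int_Ch\ge\delta'\operatorname{mult}_xC$, with $\delta'>0$ independent of $C$ and $x$.

The space $E$ is compact and Moishezon by Hironaka's Chow lemma, so it is a proper algebraic space. Seshadri's criterion holds on such spaces [Ko, Theorem 8]: a line bundle is ample if its degree on every integral curve is at least a fixed positive constant times the multiplicity at any point. Hence $-Z$ is ample on $E$, and therefore $\pi$-ample. $\square$

## 3. Taming forms satisfy the numerical condition

**Lemma 4.** *Let $V\subset\mathbb C^n$ be open and let $A\subset V$ be closed and countable. Let $\beta$ be a smooth real 1-form on $V\setminus A$ with $(d\beta)^{1,1}>0$. If $f:\overline\Delta\to V$ is a holomorphic disc with $f(\partial\Delta)\cap A=\emptyset$, then $\int_{\partial\Delta}f^*\beta\ge0$.*

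*Proof.* Since $n\ge2$, the disc $f+v$ misses $A$ for almost every small $v\in\mathbb C^n$. Apply Stokes' theorem to $f+v$ and let $v\to0$. $\square$

We now prove (2)⇒(3) in Theorem A. Let $\Omega=\theta+d\eta$ be taming, where $\eta$ has multiplier $c$. On $U_0\setminus z_0^{-1}(0)\cong B\setminus\{0\}$, formula (3) gives
$$\Omega=d\beta,\qquad \beta=\eta+d^c\sum_{m\ge0}c^mG_m .$$
The sum is locally finite, and $\beta$ is smooth up to $\partial B$.

**Step 1: $Z\ge0$.** Take a small disc in $\widehat B\setminus\{\sigma(0)\}$ that meets $E$ only at its centre, transversally, at a general point of $E_i$. By (2) it lifts to a disc $f$ in $U_0\setminus z_1^{-1}(0)$. Then $f^*\beta$ equals $\zeta_i\,d^c\log|t|$ plus a smooth form. Lemma 4, applied to $z_0\circ f$, gives
$$\zeta_i=\lim_{r\to0}\int_{|t|=r}f^*\beta\ge0 .$$

**Step 2: $c<1$.** Choose a relatively compact neighbourhood $V$ of $\partial U_0$ whose deck translates are disjoint. By Lelong's inequality there is $\delta>0$ such that every closed analytic curve in $V$ meeting $\partial U_0$ has $\Omega$-area at least $\delta$. In $g^jV$ the corresponding bound is $\delta c^j$.

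Given $N$, choose $x\in U_N$ with $z_0(x)\neq0$. Choose an affine complex line $\Lambda$ through $z_0(x)$ that misses $0$. The disc $\Lambda\cap\overline B$ lifts to a disc in $\overline U_0$ that contains $x$ and has its boundary in $\partial U_0$. The lift therefore meets $\partial U_1,\dots,\partial U_N$, and
$$\delta\sum_{j=1}^Nc^j\le\int_{\Lambda\cap B}\Omega=\int_{\Lambda\cap\partial B}\beta\le2\pi\sup_{\partial B}|\beta| .$$
Since $N$ is arbitrary, $c<1$.

**Step 3: curves.** Choose $\rho\in C_0^\infty(\widehat B)$ equal to $K|\sigma^{-1}|^2$ near $\sigma(\overline B)$, with $K$ so large that $h-dd^c\rho\le0$ on $\sigma(\overline B)$. On the compact set $W=W_0$ we have $\delta(h-dd^c\rho)\le\Omega^{1,1}$ for some $\delta>0$. For every irreducible compact curve $C\subset\widehat B$, it follows that
$$\delta\int_Ch=\delta\int_C(h-dd^c\rho)\le\int_{\widetilde C}\Omega=\int_{\widetilde C}\theta .\tag{5}$$

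By (4) and Step 1, $-Z\cdot C\ge\delta\int_Ch$. Thus $-Z$ is ample by Lemma 3. We also have $-Z\cdot C\le K\int_Ch$, so (4) and (5) give $R(c,Z)\le1-\delta/K<1$. $\square$

## 4. Construction of lcK forms

**Lemma 5 (gluing).** *Let $c<1$. Suppose that $w$ is smooth on $\overline U_0\setminus z_1^{-1}(0)$, that $\theta+dd^cw>0$ there, and that $w\to-\infty$ uniformly as $z_1\to0$. Then there is $u\in C^\infty(\widetilde X)$ with $u\circ g=cu$ and $\theta+dd^cu>0$.*

*Proof.* The function $w$ is smooth on the compact set $W_0$. Since $c<1$, after adding a large constant we may assume that
$$w>1\ \text{ on }W_0,\qquad \min_{\partial U_1}w-1>c\,\bigl(\max_{\partial U_0}w+1\bigr).\tag{6}$$
Put $w_m=c^m\,w\circ g^{-m}$ on $U_m\setminus z_{m+1}^{-1}(0)$, and $w_m=-\infty$ elsewhere. Let $(\tau_m)_{m\in\mathbb Z}$ be independent random variables with a common smooth density supported in $(-1,1)$. Define the regularized maximum
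$$u(x)=\mathbb E\Bigl[\,\sup_{m\in\mathbb Z}\bigl(w_m(x)+c^m\tau_m\bigr)\Bigr].$$
Since $w_{m+1}\circ g=c\,w_m$, we have $u\circ g=cu$.

The supremum is always positive, because on $U_j\setminus U_{j+1}$ the $j$-th term is positive by (6).

Choose $r>0$ such that $w<-1$ on $\{|z_1|<r\}$. Then the $m$-th term is negative on the open set $O_m=\{|z_{m+1}|<r\}$. By (1) there is an integer $J$, independent of $m$, with $U_{m+J}\subset O_m$.

Fix $x\in\widetilde X$. Near $x$, and for all values of the $\tau$'s, the $m$-th term does not attain the supremum in any of the following cases.

* If $x\notin\overline U_m$, the term is $-\infty$.
* If $x\in\partial U_m$, the term is smaller than the $(m-1)$-th, by (6).
* If $x\in O_m$, the term is negative.

The first case covers all large $m$ and the third covers all very negative $m$, on a common neighbourhood of $x$. So only finitely many indices remain. For each of them, $w_m$ is smooth near $x$ and $\theta+dd^cw_m>0$.

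Thus near $x$ we have $u=M(w_{m_1},\dots,w_{m_l})$, where $M$ is smooth and convex, $\partial_iM\ge0$, and $\sum_i\partial_iM=1$ (cf. [De, I.5.18]). Hence $u$ is smooth and
$$\theta+dd^cu\ \ge\ \sum_i\partial_iM\cdot(\theta+dd^cw_{m_i})>0.\qquad\square$$

We now prove (3)⇒(1) in Theorem A, by constructing a function $w$ as in Lemma 5. Choose $\varepsilon>0$ with $(1+2\varepsilon)R(c,Z)\le1$.

**Step 1: ample truncations.** We claim that for every $N\geq2$ the divisor
$$-D_N=-Z_0-(1+\varepsilon)\sum_{m=1}^{N-1}c^mZ_m$$
is ample on $B_N$.

Consider positive weights $t_0,\dots,t_{N-1}$ such that
$$t_m<(1+2\varepsilon)\,c^{m-j}\,t_j\qquad\text{for all }j<m.\tag{7}$$
Let $\Gamma\subset B_N$ be an irreducible compact curve, and let $j$ be the largest index for which $\Gamma$ is contracted in $B_j$. Then $\Gamma$ is the strict transform of a compact curve $C$ in the last copy of $\widehat B$ in $B_{j+1}$. By the projection formula,
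$$-\Bigl(\sum_m t_mZ_m\Bigr)\cdot\Gamma=t_j(-Z\cdot C)-\sum_{j<m<N}t_m\,Z_{m-j}\cdot\widetilde C\ \ge\ 0 .$$
The inequality follows from $Z\ge0$, from (7), and from the choice of $\varepsilon$.

So all weights in the open set (7) give nef divisors. The weights of $D_N$ lie in this set. By (b), $-D_N$ remains nef after subtracting a small ample divisor. The claim follows from (a).

**Step 2: the potential.** By (c) there is a function $v$ on $B_N$, smooth up to the boundary, such that
$$\omega_N=\alpha_0+(1+\varepsilon)\sum_{m=1}^{N-1}c^m\alpha_m+dd^cv>0 .$$
On $\overline U_0\setminus z_1^{-1}(0)$ define
$$w=v\circ q_N+\varepsilon\sum_{m=1}^{N-1}c^mG_m-\sum_{m\ge N}c^mG_m .$$
This function is smooth, because the sum is locally finite and $z_m^{-1}(0)\subset z_1^{-1}(0)$ for $m\ge1$. By (3) and (2),
$$\theta+dd^cw=q_N^*\omega_N>0 .$$

**Step 3: the tail.** All coefficients of $Z$ are positive, and the common zero set of the components of $\pi$ is $E$. By the Nullstellensatz there are $\ell,\ell'>0$ with
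$$\ell\log|\pi|-K\le G\le\ell'\log|\pi|+K .$$
By (1), $|z_1|\le|z_m|$ on $U_m$ for $m\ge1$. Outside $U_m$ we have $G_m=0$. So on $U_1$, uniformly in $m\ge1$,
$$\ell\log|z_1|-K\le G_m\le K,\qquad G_1\le\ell'\log|z_1|+K.\tag{8}$$
Therefore
$$w\le\Bigl(\varepsilon c\,\ell'-\frac{\ell\,c^N}{1-c}\Bigr)\log|z_1|+K_N\qquad\text{on }U_1 .$$
For large $N$ the coefficient is positive, so $w\to-\infty$ uniformly as $z_1\to0$. Lemma 5 now gives an lcK form $\theta+dd^cu$ in the given class. Since (1)⇒(2) is trivial, the three conditions are equivalent.

**The set of multipliers.** If $\pi$ is not projective, condition (3) never holds. If $\pi$ is projective, there is an ample exceptional divisor, because $\operatorname{Pic}(B)=0$.

Let $-Z$ be ample. Comparing vanishing orders in (8) along the branches of $\widetilde C$, and then using Seshadri's criterion, we get
$$0\le Z_m\cdot\widetilde C\le\ell\operatorname{mult}_{\sigma(0)}C\le K(-Z\cdot C),$$
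uniformly in $m\ge1$ and $C$. Hence $R(\cdot,Z)$ is continuous and nondecreasing on $[0,1)$, with $R(0,Z)=0$. So the multipliers allowed for $Z$ form a nonempty interval $(0,c_Z)$. The union of these intervals over $Z$ is an interval $(0,c_X)$. This completes the proof of Theorem A. $\square$

## 5. Modifications over a finite set

**Proposition 6.** *Let $X$ be a Kato manifold, and let $\mu:X'\to X$ be a projective modification over a finite set $F$, with $X'$ smooth. Then $\mathcal C(X')=\mathcal T(X')=\mathcal C(X)$.*

*Proof.* The inclusion $\mathcal C(X)\subset\mathcal C(X')$ is the usual blow-up construction. Take a curvature form of a $\mu$-ample exceptional divisor, supported near the exceptional set and positive on $\ker d\mu$. Extend it to the cover with multiplier $c$, and add a large multiple of the pulled-back lcK form.

It remains to show that $\mathcal T(X')\subset\mathcal C(X)$. Replacing $B$ by a slightly smaller ball does not change $X$. We may therefore assume that the preimage $\widetilde F\subset\widetilde X$ of $F$ misses the spheres $\partial U_m$.

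Let $\Omega$ be a taming form for $X'$ with multiplier $c$. Mayer–Vietoris gives $H^2(X\setminus F;c)=H^2(X;c)$. So $\Omega=\theta+d\eta$ on $\widetilde X\setminus\widetilde F$, for some $Z$ and some $\eta$ with multiplier $c$.

Steps 1 and 2 of §3 apply with discs and lines chosen to miss the countable set $\widetilde F$. In Step 3, the bound $\delta(h-dd^c\rho)\le\Omega^{1,1}$ holds on $W_0\setminus\widetilde F$, since the preimage of $W_0$ in the cover of $X'$ is compact. The last equality in (5) can be replaced by
$$\int_{\widetilde C\setminus\widetilde F}\Omega\le\int_{\widetilde C}\theta .$$

To prove this inequality, remove from the normalization of $\widetilde C$ small discs $\Delta_l$ around the points over $\widetilde F$. Near the corresponding points of $\widetilde X$, write $\theta=d\eta_0$. Lemma 4, applied to $\eta+\eta_0$, gives $-\int_{\partial\Delta_l}\eta\le\int_{\Delta_l}\theta$. Now apply Stokes' theorem on the complement of the discs and let them shrink.

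Thus $(c,Z)$ satisfies condition (3) of Theorem A, and $c\in\mathcal C(X)$. $\square$

## 6. Surfaces: proof of Theorem B

By Proposition 6 we may take $S'=S$. The map $\pi$ is a composition of blow-ups of infinitely near points $x_1=0,x_2,\dots,x_b$. The tower $(B_N)$ blows up copies $x_{i,m}$ of these points, $m\ge0$, with $x_{1,m}=o_m$.

We use the classical proximity relation: write $x'\to x$ if $x'$ lies on the strict transform of the exceptional curve of $x$. Define a $b\times b$ matrix $P(c)$ by
$$P_{ij}(c)=\sum_{m\ge0:\ x_{j,m}\to x_{i,0}}c^m .$$
By Lemma 2 its entries are polynomials with nonnegative coefficients. The matrix $P(0)$ is strictly upper triangular.

**Step 1: the numerical condition.** Write $Z=\sum a_i\mathcal E_i$, where $\mathcal E_i$ is the total transform of the exceptional curve of $x_i$. Total transforms are mutually orthogonal and have square $-1$. The strict transform of an exceptional curve is its total transform minus those of the points proximate to it. Hence
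$$-Z\cdot E_i=\bigl((I-P(0))a\bigr)_i,\qquad \int_{\widetilde E_i}\theta=\bigl((I-P(c))a\bigr)_i .\tag{9}$$

The $E_i$ are the only irreducible compact curves in $\widehat B$, and $(I-P(0))^{-1}=\sum_rP(0)^r$ has nonnegative entries. So condition (3) of Theorem A is equivalent to the componentwise inequalities
$$c<1,\qquad a>0,\qquad P(c)\,a<a .\tag{10}$$

A vector $a>0$ with $P(c)a<a$ exists if and only if $\sum_rP(c)^r$ converges. Indeed, such a vector satisfies $P(c)a\le(1-\varepsilon)a$ for some $\varepsilon>0$, which gives convergence. Conversely, one can take $a=\sum_rP(c)^r\mathbf 1$.

**Step 2: comparison with the germ.** Let $d_{j,m}\ge1$ be the vanishing order of the pull-back of $\mathfrak m_0$ along the exceptional curve of $x_{j,m}$. Then $d_{1,m}=\operatorname{ord}_0\gamma^m$. We have $d_{1,0}=1$, and for every other point $x'$,
$$d_{x'}=\sum_{x'\to x}d_x .$$
So the row vector $d(c)=\bigl(\sum_md_{j,m}c^m\bigr)_j$ satisfies $d=e_1+dP$. Therefore
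$$d(c)=e_1\sum_{r\ge0}P(c)^r .\tag{11}$$
This is an identity of power series with nonnegative coefficients, so it holds for all $c>0$ with values in $[0,\infty]$.

We claim that
$$\sum_rP(c)^r\ \text{ converges}\iff\sum_m(\operatorname{ord}_0\gamma^m)\,c^m<\infty .\tag{12}$$
The forward implication follows from (11).

For the converse, note that $x_{j,m}$ is proximate to at most two points. Each of them is either an earlier $x_{i,m}$, or a point to which $x_{1,m}$ is also proximate. By induction, $d_{j,m}\le2^{j-1}d_{1,m}$. So if the series on the right of (12) converges, the first row of $\sum_rP(c)^r$ is finite.

For each $j$ we have $d_{j,0}>0$, so (11) gives some $r_0$ with $(P(c)^{r_0})_{1j}>0$. Hence the $j$-th row of $\sum_rP(c)^r$ is bounded by a multiple of the first row. This proves (12).

**Step 3: conclusion.** The left side of (12) says that $P(c)$ has spectral radius less than $1$. This is an open condition, and it holds for small $c$. The sequence $\operatorname{ord}_0\gamma^m$ is supermultiplicative, so the limit $k(S)\ge1$ exists and the series on the right has radius of convergence $1/k(S)$. Thus (10) has a solution exactly when $0<c<1/k(S)$.

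For such $c$, suppose that a class is positive on all compact curves of $\widetilde S$. By (9), $(I-P(c))a>0$. Applying $\sum_rP(c)^r$ gives $a>0$. So (10) holds and the class contains an lcK form. The converse is clear. $\square$

## 7. Bi-Hermitian surfaces: proof of Theorem C

We use the following known results.

* **(F1)** A bi-Hermitian structure determines a flat bundle $L$ with positive real holonomy and a nonzero section of $K_S^{-1}\otimes L$. The zero set of this section is $\{J_+=J_-\}\sqcup\{J_+=-J_-\}$ [AGG].
* **(F2)** If $J_+\neq J_-$ everywhere, then $S$ has an $L^*$-valued taming form [ABD, §2].
* **(F3)** Suppose that $S$ is of class VII, that $H^0(S,K_S^{-1}\otimes L)\ne0$, and that $S$ has an $L^*$-valued lcK form. Then $S$ has a bi-Hermitian structure with bundle $L$ and with $J_+\ne J_-$ everywhere [ABD, Theorem 1.1 and §2].
* **(F4)** The minimal model of a bi-Hermitian class VII surface is a Hopf surface or a Kato surface [Ap, Dl2].
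* **(F5)** On Hopf surfaces and their blow-ups, every Lee class of a taming form is the Lee class of an lcK metric [AD1, Propositions 4.3 and 5.1].

**Proof of (1).** Sufficiency is (F3). Conversely, (F1) gives the section and (F2) gives an $L^*$-valued taming form. By (F4), either (F5) or Theorem B applies, and yields an $L^*$-valued lcK form. $\square$

**Proof of (2).** Let $S$ be intermediate. Its only irreducible curves are the images of the $\widetilde E_i$. Their union is connected and their intersection matrix is negative definite [Dl1, Dl2]. By adjunction and minimality, $K_S\cdot C\ge0$ for each of them.

Let $L_c$ be the flat bundle for which $L_c^*$-valued forms are forms with multiplier $c$. Sections of $K_S^{-1}\otimes L_c$ are then bivector fields $\Pi$ on $\widetilde S$ with $g^*\Pi=c^{-1}\Pi$. The following computation is known (cf. [Dl2, AD2]); we include it to fix the normalization:
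$$H^0(S,K_S^{-1}\otimes L_c)\ne0\iff (k-1)\mid s\ \text{ and }\ c=k\lambda .\tag{13}$$

Suppose that $\Pi\ne0$ is a section. By (2) and Hartogs' theorem, it induces a germ $f\,\partial_x\wedge\partial_y$ at $0\in B$. Since $z_0\circ g=\gamma\circ z_0$, equivariance reads
$$k\lambda\,y^{s+k-1}f=c\,f\circ\gamma .\tag{14}$$
The zeros of $f$ come from curves of $S$, so they lie in $\bigcup_m\gamma^{-m}(0)=\{y=0\}$. Thus $f$ is $y^r$ times a unit. Comparing leading terms in (14) gives $(r-1)(k-1)=s$ and $c=k\lambda$.

Conversely, assume these two relations. Then $f=y^r$ solves (14). Pull back $f\,\partial_x\wedge\partial_y$ by $z_0$ to $U_m$ for large $m$, and extend it equivariantly. This gives a meromorphic section of $K_S^{-1}\otimes L_c$.

Write its divisor as $D=D_+-D_-$, with $D_\pm$ effective and without common components. Every curve $C$ satisfies $D\cdot C=-K_S\cdot C\le0$. If $D_-\ne0$, then $D\cdot D_-=D_+\cdot D_--D_-^2>0$, a contradiction. So the section is holomorphic, which proves (13).

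The divisor $D$ of a nonzero section is nonzero and effective, and $D\cdot C\le0$ for all $C$. Its support therefore contains every curve that meets it. So the support is the union of all curves, which is connected.

By (F1), any bi-Hermitian structure on $S$ thus has $J_+\neq J_-$ everywhere, after replacing $J_-$ by $-J_-$ if necessary. By part (1), (13) and Theorem B, such a structure exists if and only if $(k-1)\mid s$ and $k\lambda\in(0,1/k)$. $\square$

For example, the Kato surface with germ $(\lambda xy+y,\ y^2)$ is bi-Hermitian exactly when $\lambda$ is real and $0<\lambda<1/4$.
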